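\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbf P}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\tc}{\tau_{\mathrm{cov}}}
\newcommand{\thit}{t_{\mathrm{hit}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cin}{in}
\DeclareMathOperator{\Cout}{out}

\title{Nonconcentration of cover times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\tc$ be the cover time of simple random walk on an arbitrary connected graph with $n$ vertices, started at an arbitrary vertex $v$. We prove that
\[
\P_v(\tc=t)\le \frac{C\log n}{t}
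\]
for all $t\ge1$, with a universal constant $C$. We also prove that every limit law of $\tc$ in a window of width $t/\log n$ around a time $t$ is a Gumbel law with an independent random shift. As a consequence,
\[
\Var_v(\tc)\ge\Bigl(\frac{\pi^2}{6}-o(1)\Bigr)n^2
\]
on every graph, with equality for the complete graph. On vertex-transitive graphs we obtain the corresponding results on the scale of the maximal hitting time.

The starting point is an exact decomposition: given the last vertex to be visited, the cover time is the running time of Wilson's algorithm plus an independent nonnegative random variable.
\end{abstract}

\section{Introduction}

\subsection{Cover times}

Let $G=(V,E)$ be a connected simple graph with $n\ge2$ vertices, and let $X_t$ be simple random walk on $G$, with law $\P_v$ when it starts at $v$. Put $\tau_y=\min\{t\ge0:X_t=y\}$. The \emph{cover time} is the random variable $\tc=\max_y\tau_y$.

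Gurel-Gurevich and Nachmias \cite{GN} found that no choice of graph can make a return time concentrated. On any infinite connected graph, a walk that has not yet returned to its starting point $v$ does so at time $t$ with probability at most $C\log(d_vt)/t$, where $d_v$ is the degree of $v$. We show that the cover time, which depends on the entire history of the walk, obeys a law of the same form on every finite graph. We also determine the most concentrated shape that its distribution can have.

\begin{theorem}\label{thm:local}
There is a universal constant $C$ such that for every $G$, every $v\in V$ and every $t\ge1$ with $\P_v(\tc\ge t)>0$,
\[
\P_v(\tc=t\mid\tc\ge t)\le\frac Ct\,\log\frac{n^2}{\P_v(\tc\ge t)} .
\]
In particular, $\P_v(\tc=t)\le 2C\,t^{-1}\log n$ for all $t\ge1$.
\end{theorem}

\begin{theorem}\label{thm:gumbel}
Take any sequence of connected graphs whose number of vertices $n$ tends to infinity, any starting vertices $v$ and any times $t>0$. Suppose that
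\[
\P_v\Bigl(\tc\le t+s\,\frac{t}{\log n}\Bigr)\longrightarrow F(s)\qquad\text{for all }s\in\R .
\]
Then there is a random variable $Z$ with values in $[0,\infty]$ such that
\begin{equation}\label{eq:gumbel}
F(s)=\E\exp(-Ze^{-s}).
\end{equation}
\end{theorem}

By Helly's theorem, the limit $F$ always exists along a subsequence, so Theorem \ref{thm:gumbel} assumes nothing about the graphs. The right side of \eqref{eq:gumbel} is the distribution function of $\mathcal G+\log Z$, where $\mathcal G$ is a standard Gumbel variable independent of $Z$. The values $Z=0$ and $Z=\infty$ account for mass outside the window; on the cycle, for instance, no mass stays in the window. Since $\Var\mathcal G=\pi^2/6$, we obtain the following.

\begin{corollary}\label{cor:var}
Uniformly over connected graphs with $n$ vertices and over starting vertices,
\[
\Var_v(\tc)\ge\Bigl(\frac{\pi^2}6-o(1)\Bigr)\Bigl(\frac{\E_v\tc}{\log n}\Bigr)^2\ge\Bigl(\frac{\pi^2}6-o(1)\Bigr)n^2 .
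\]
\end{corollary}

All three statements are sharp. On the complete graph, $\tc$ is a sum of independent geometric variables with parameters $k/(n-1)$, $1\le k<n$. Its mean is $n\log n+O(n)$, its variance is $(\pi^2/6+o(1))n^2$, and \eqref{eq:gumbel} holds with $t=n\log n$ and $Z=1$. By Chebyshev's inequality, some value $t=n\log n+O(n)$ has probability at least $c/n$, which matches Theorem \ref{thm:local}.

The mean of the cover time is well understood on general graphs. Feige \cite{Fe} proved that
\begin{equation}\label{eq:feige}
\E_v\tc\ge(1-o(1))\,n\log n
\end{equation}
for every graph and every $v$, and Ding, Lee and Peres \cite{DLP} determined $\max_v\E_v\tc$ up to a constant factor. The general results on its distribution, due to Aldous \cite{Al} and Zhai \cite{Zh}, bound the fluctuations from \emph{above}. We know of no earlier lower bound on the fluctuations that holds for all graphs.

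Limit laws have been found family by family. The limit is Gumbel for tori of dimension at least three \cite{Be}, for bounded-degree transitive graphs of small enough diameter \cite{BHT}, and for random regular graphs \cite{HK}. It is a randomly shifted Gumbel law for the binary tree \cite{CLS,DRZ1}; see also \cite{DRZ2} for Brownian motion on the two-dimensional torus. In these families of graphs the window has width of order $t/\log n$. Theorem \ref{thm:gumbel} shows that the form of the limit is forced on every graph. It does not prove tightness or identify $Z$, both of which depend on the geometry.

The closest results in spirit concern hitting times. Norris, Peres and Zhai \cite{NPZ} proved that $\P_v(\tau_y=t)\le 4e\,t^{-1}\log n$, and Chiclana \cite{Ch} obtained lower bounds on $\Var_v\tau_y$. Summing the first bound over $y$ gives an estimate for $\tc$ that is weaker than Theorem \ref{thm:local} by a factor of $n$.

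Our proofs rest on two exact identities. Lemma \ref{lem:decomp} states that, given the last vertex visited, the running time of Wilson's algorithm \cite{Wi} is an independent summand of $\tc$. This takes the place of the spectral representation of return times in \cite{GN}. Lemma \ref{lem:poisson} states that the time needed to cover a finite set by a Poisson process of arbitrary random subsets is a mixture of classical coupon collector times.

\subsection{Transitive graphs}

Let $\thit=\max_{x,y}\E_x\tau_y$. Matthews' bound \cite{Mat} gives $\E_v\tc\le(1+\log n)\thit$. Thus $\thit$ is at least of the order of the window in Theorem \ref{thm:gumbel} when $t=\E_v\tc$, and it can be much larger. On transitive graphs our results hold on this larger scale.

\begin{theorem}\label{thm:transitive}
\textup{(i)} There is a universal constant $C$ such that on every finite connected vertex-transitive graph, for all $t$,
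\[
\P_v(\tc=t)\le \frac{C}{\thit}\,\P_v(\tc\ge t).
\]
\textup{(ii)} Take such graphs with $n\to\infty$, and times $t$ with $t/\thit\to\infty$. Then every pointwise limit of $s\mapsto\P_v(\tc\le t+s\,\thit)$ has the form \eqref{eq:gumbel}. In particular, if $\thit=o(\E_v\tc)$, then $\Var_v(\tc)\ge(\pi^2/6-o(1))\,\thit^2$.
\end{theorem}

The condition $\thit=o(\E_v\tc)$ is Aldous' criterion for $\tc/\E_v\tc$ to tend to $1$; see \cite{Al,He}. No bound on the degrees is needed, and the theorem applies in particular to two-dimensional tori.

\subsection{Extensions and questions}

Lemma \ref{lem:decomp} holds for every irreducible finite Markov chain. The first inequality of Theorem \ref{thm:local} holds, with the same proof, for every irreducible reversible chain if $n^2$ is replaced by $n/\sqrt{\mu(v)}$, where $\mu$ is the stationary distribution. Some dependence on $\mu(v)$ is needed, because a strongly biased walk covers a path in an almost deterministic time. Rotation of a cycle shows that reversibility is needed too.

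Does the bound $Ct^{-1}\log n$ hold for the time to visit all vertices of an arbitrary set $A\subset V$? The case $|A|=1$ is in \cite{NPZ}, and the case $A=V$ is Theorem \ref{thm:local}. Also, which laws of $Z$ can occur in Theorem \ref{thm:transitive}?

\subsection{Notation}

We write $P$ for the transition matrix and $\mu(x)=d_x/2|E|\ge n^{-2}$ for the stationary distribution. Inner products and norms of functions are taken with respect to $\mu$, and $\|\cdot\|$ applied to a difference of probability measures is the total variation distance. For $A\subset V$ we put $\tau_A=\min_{y\in A}\tau_y$ and $\tc(A)=\max_{y\in A}\tau_y$. In a sequence of graphs the index is suppressed, and ``with high probability'' means with probability tending to $1$.

\section{Proof of Theorem \ref{thm:local}}\label{sec:local}

Let $Y=X_{\tc}$ be the last vertex to be visited. Let $Q_y$ be the restriction of $P$ to $V\setminus\{y\}$, and let $\theta_y<1$ be its spectral radius. The matrix $Q_y$ is self-adjoint in $L^2(\mu)$, so its eigenvalues are real.

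\begin{lemma}[Decomposition]\label{lem:decomp}
Suppose that $\P_v(Y=y)>0$. Conditioned on $Y=y$, the cover time is distributed as $n-1+B+R$, where $B$ and $R$ are independent, take nonnegative integer values, and
\begin{equation}\label{eq:pgf}
\E z^B=\frac{\det(I-Q_y)}{\det(I-zQ_y)} .
\end{equation}
\end{lemma}

The variable $n-1+B$ is distributed as the number of steps of Wilson's algorithm with root $y$ \cite{Mar}, although we will not need this. The proof combines the encoding of paths used in the BEST theorem with Wilson's cycle popping. These tools were applied to the spanning trees generated by a covering walk by Hu, Lyons and Tang \cite{HLT} and by Fredes and Marckert \cite{FM}. A decomposition of hitting times along the loop erasure appears in \cite{NPZ}.

\begin{proof}
A \emph{system} $\sigma$ assigns to each $u\ne y$ a finite, possibly empty, word $\sigma_u$ with letters in $V$. Let $|\sigma|$ be its total number of letters. Its weight $w(\sigma)$ is the product of $P(u,x)$ over all $u$ and all letters $x$ of $\sigma_u$, counted with multiplicity. Let $\Cout_\sigma(u)$ be the length of $\sigma_u$, with $\Cout_\sigma(y)=0$, and let $\Cin_\sigma(u)$ be the total number of occurrences of the letter $u$. Call $\sigma$ \emph{balanced} if $\Cin_\sigma=\Cout_\sigma$. Concatenation and prefixes of systems are defined vertex by vertex.

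MacMahon's master theorem (see \cite{CF}) is the identity
\begin{equation}\label{eq:macmahon}
\sum_{\beta\text{ balanced}}w(\beta)z^{|\beta|}=\frac1{\det(I-zQ_y)} .
\end{equation}
The series converges at $z=1$ because $\theta_y<1$.

Consider a path from $v$ that visits every vertex and reaches $y$ for the first time at its last step. Let $\sigma_u$ list, in order, the destinations of its steps out of $u$. The path has probability $w(\sigma)$ and length $|\sigma|$, it is determined by $\sigma$, and
\begin{enumerate}
\item[(a)] $\Cout_\sigma-\Cin_\sigma=\mathbf 1_v-\mathbf 1_y$;
\item[(b)] every word is nonempty, and the arrows from each $u$ to the last letter of $\sigma_u$ form a spanning tree directed towards $y$.
\end{enumerate}
Property (b) holds because the time of the last visit increases along each arrow.

Conversely, every system satisfying (a) and (b) comes from such a path. Start at $v$, and always move to the first unused letter at the current vertex. By (a), this can stop only at $y$, and the letters left unused then form a balanced system. Suppose that some $u$ has an unused letter. Then the last letter $x$ of $\sigma_u$ is unused, so by balance $\sigma_x$ has an unused letter too. Following the tree in (b), we find an unused letter at $y$, which is absurd. So all letters are used.

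Next, let $\beta$ and $\beta'$ be balanced prefixes of one system, and let $\beta''$ take the longer of the two words at each vertex. Then
\[
\Cin_{\beta''}\ge\max(\Cin_\beta,\Cin_{\beta'})=\max(\Cout_\beta,\Cout_{\beta'})=\Cout_{\beta''}.
\]
Both sides sum to $|\beta''|$, so $\beta''$ is balanced. Hence every system has a unique maximal balanced prefix. Equivalently, it factors uniquely as $\beta\rho$, where $\beta$ is balanced and $\rho$ is \emph{reduced}, that is, has no nonempty balanced prefix.

Apply this factorization to $\sigma$ with its last letters removed. We get $\sigma=\beta\rho\chi$, where $\chi$ is a tree as in (b), with one letter at each vertex other than $y$. Condition (b) concerns only $\chi$, and condition (a) concerns only $\rho\chi$. There is therefore no constraint on $\beta$, and
\[
\E_v\bigl[z^{\tc};Y=y\bigr]=z^{n-1}\sum_{\beta\text{ balanced}}w(\beta)z^{|\beta|}\;\sum_{\rho,\chi}w(\rho\chi)z^{|\rho|},
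\]
where the last sum is over reduced $\rho$ and trees $\chi$ such that $\rho\chi$ satisfies (a). Both series have nonnegative coefficients. Dividing by the value at $z=1$ and using \eqref{eq:macmahon} proves the lemma.
\end{proof}

If all eigenvalues of $Q_y$ were nonnegative, then $B$ would be a sum of independent geometric variables, one of them with parameter $1-\theta_y$. The next lemma deals with negative eigenvalues.

\begin{lemma}\label{lem:hazard}
For all $v,y$ and $t$,
\[
\P_v(\tc=t,\,Y=y)\le129\,(1-\theta_y)\,\P_v(\tc\ge t,\,Y=y).
\]
\end{lemma}

\begin{proof}
Write $\theta=\theta_y$. We may assume that $\theta\ge128/129$ and $\P_v(Y=y)>0$. Put $p_k=\theta^{-k}\Tr Q_y^k\ge0$. The eigenvalues of $Q_y/\theta$ lie in $[-1,1]$, and one of them equals $1$ by the Perron--Frobenius theorem. Hence $p_{2j}\ge1$ and $p_{2j}+p_{2j+1}\ge2$. Define
\[
\alpha_1=0,\qquad\alpha_{2j}=\min(p_{2j},2),\qquad\alpha_{2j+1}=2-\alpha_{2j}\qquad(j\ge1).
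\]
Then $0\le\alpha_k\le\min(p_k,2)$, $\alpha_{2j}\ge1$, and $m-1\le\sum_{k\le m}\alpha_k\le m$. Summation by parts shows that $\sum_{k\le m}\alpha_k/k$ lies between $\sum_{k=2}^m1/k$ and $\sum_{k=1}^m1/k$. Thus
\[
\frac{m+1}2\le E_m:=\exp\Bigl(\sum_{k\le m}\frac{\alpha_k}k\Bigr)\le2(m+1)\qquad(m\ge0).
\]

Write $\exp(\sum_k\alpha_kz^k/k)=\sum_ja_jz^j$, and let $S_j=a_0+\dots+a_{j-1}$. Then $S_j\le E_{j-1}\le2j$. For a lower bound, take $m=\lfloor j/2\rfloor$. The coefficients of $E_m^{-1}\exp(\sum_{k\le m}\alpha_kz^k/k)$ form a probability distribution with mean at most $j/2$, so Markov's inequality gives $S_j\ge E_m/2\ge j/8$.

Differentiating the series gives $ja_j=\sum_{k=1}^j\alpha_ka_{j-k}$. Hence $ja_j\le2S_j$, and keeping only the even $k$ gives $ja_j+(j+1)a_{j+1}\ge S_j$. Together with $a_0=1$, this yields
\begin{equation}\label{eq:aj}
a_j\le4\quad\text{and}\quad a_j+a_{j+1}\ge\tfrac1{16}\qquad\text{for all }j\ge0 .
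\end{equation}

We have $1/\det(I-zQ_y)=\exp(\sum_kp_k(\theta z)^k/k)$ and $p_k\ge\alpha_k$. Therefore the variable $B$ in \eqref{eq:pgf} has an independent summand $B'$ with $\P(B'=j)$ proportional to $a_j\theta^j$. By \eqref{eq:aj}, for $j\ge0$,
\[
\frac{\P(B'=j)}{\P(B'\ge j)}\le\frac{4\theta^j}{\theta^{j+1}/(16(1-\theta^2))}\le\frac{128(1-\theta)}\theta\le129(1-\theta).
\]
The inequality $\P(B'=j)\le129(1-\theta)\P(B'\ge j)$ thus holds for all integers $j$. It is preserved when an independent integer variable is added to $B'$, so Lemma \ref{lem:decomp} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
We take $C=258$. The case $t=1$ is trivial, so let $t\ge2$ and put $p=\P_v(\tc\ge t)$. Summing Lemma \ref{lem:hazard} over $y$ gives
\begin{equation}\label{eq:hazard}
\P_v(\tc=t\mid\tc\ge t)\le129\,\E_v[1-\theta_Y\mid\tc\ge t].
\end{equation}
For $y\ne v$,
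\[
\P_v(\tc\ge t,\,Y=y)\le\P_v(\tau_y\ge t)=(Q_y^{t-1}\mathbf 1)(v)\le\mu(v)^{-1/2}\theta_y^{t-1}\le n\,e^{-(t-1)(1-\theta_y)} .
\]
Consequently $\E_v[e^{(t-1)(1-\theta_Y)}\mid\tc\ge t]\le n^2/p$. By Jensen's inequality, the expectation in \eqref{eq:hazard} is at most $(t-1)^{-1}\log(n^2/p)$, which proves the first assertion. The second follows because $p\log(n^2/p)$ is increasing on $(0,1]$.
\end{proof}

\section{Preliminaries on random coverings}\label{sec:poisson}

Let $\M$ be the class of functions on $(0,\infty)$ of the form
\[
u\mapsto\E(1-e^{-u})^N=\sum_{k\ge0}\P(N=k)(1-e^{-u})^k,
\]
where $N$ takes values in $\{0,1,\dots,\infty\}$. This class is convex. It is also closed under pointwise limits: pass to a subsequence along which each $\P(N=k)$ converges, and use dominated convergence.

Covering by independent random subsets is a standard model for cover times; see \cite{Al}. The next lemma allows arbitrary dependence between the elements of a subset. As in Matthews' method \cite{Mat}, its proof looks for the elements one at a time.

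\begin{lemma}\label{lem:poisson}
Let $U$ be a finite set, and let $\nu$ be a finite measure on the subsets of $U$ such that $0<\nu\{S:y\in S\}\le1$ for every $y\in U$. Consider a Poisson process of points $(u,S)$ with intensity $du\otimes\nu$, where $u>0$. Let $\Gamma$ be the first time at which the sets that have arrived cover $U$. Then $u\mapsto\P(\Gamma\le u)$ belongs to $\M$.
\end{lemma}

\begin{proof}
Fix an ordering of $U$ and explore the process in rounds. Suppose that $(y_i,u_i,S_i)$ are known for $i<j$. If these sets $S_i$ cover $U$, stop. Otherwise let $y_j$ be the first element outside their union, and let $(u_j,S_j)$ be the earliest point of the process with $y_j\in S_j$. Each $u_j$ is at most $\Gamma$, and the sets found cover $U$. Hence $\Gamma=\max_ju_j$, with $\max\varnothing=0$.

Before round $j$ we have examined the region $\bigcup_{i<j}\{(u,S):u\le u_i,\ y_i\in S\}$. Its only points are the $(u_i,S_i)$, and none of these sets contains $y_j$. Off this region the process is conditionally Poisson with its original intensity. So $(u_j,S_j)$ is conditionally distributed as the first point of a Poisson process with intensity $du\,\nu_u(dS)$, where $\nu_u$ is the restriction of $\nu$ to
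\[
\{S:\ y_j\in S,\text{ and }y_i\notin S\text{ for all }i<j\text{ with }u_i\ge u\}.
\]
The mass $|\nu_u|$ is at most $1$, and $\nu_u$ depends on $u$ only through the position of $u$ relative to $u_1,\dots,u_{j-1}$.

We now simulate the exploration from independent mean one exponential variables $\xi_1,\xi_2,\dots$ and independent auxiliary randomness. In round $j$, read unused variables $\xi_k$ one at a time. By lack of memory, the successive record values among the variables read in this round form a Poisson process of rate $1$. At each record value $u$, end the round with probability $|\nu_u|$; if it ends, put $u_j=u$ and sample $S_j$ from $\nu_u/|\nu_u|$. By thinning, $(u_j,S_j)$ has the correct conditional law. The round ends almost surely, since $|\nu_u|$ is a positive constant for large $u$.

The value $u_j$ is the largest variable read in round $j$. So $\Gamma$ is distributed as $\max_{k\le N}\xi_k$, where $N$ is the total number of variables read. The simulation uses these variables only through comparisons between them. Thus the event $\{N=k\}$ is determined by the auxiliary randomness and the relative order of $\xi_1,\dots,\xi_k$, and it is independent of $\max(\xi_1,\dots,\xi_k)$. Therefore $\P(\Gamma\le u)=\sum_k\P(N=k)(1-e^{-u})^k$.
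\end{proof}

\section{Proof of Theorem \ref{thm:gumbel}}\label{sec:gumbel}

Here is the plan. Suppose that the cover time falls in the window with probability bounded away from zero. Lemma \ref{lem:decomp} then leaves room for only boundedly many eigenfunctions that relax slowly on the scale of the window. Each of them must be localized, since otherwise the times to cover its positive and its negative set would both be spread out. It follows that the walk mixes quickly from a typical vertex. The last stretch of the walk can then be cut into nearly independent pieces, to which Lemma \ref{lem:poisson} applies.

A constant $F$ has the form \eqref{eq:gumbel} with $Z\in\{0,\infty\}$. To treat Theorems \ref{thm:gumbel} and \ref{thm:transitive} together, we work in the following setting. We have a sequence of graphs, initial distributions, times $t$ and scales $h$ such that
\begin{equation}\label{eq:setting}
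T:=t/h\to\infty,\qquad\sqrt t=o(h),\qquad\P(\tc\le t+sh)\to F(s)\quad(s\in\R),
\end{equation}
where $F$ is continuous and not constant.

We pass to continuous time and let the walk jump at rate $h$. The number of jumps up to time $T+s$ is $t+sh+o(h)$ with high probability. Since $F$ is continuous, the cover time of the continuous-time walk satisfies
\begin{equation}\label{eq:cont}
\P(\tc\le T+s)\to F(s).
\end{equation}
In the lemmas of this section, $X$ and all hitting and cover times refer to the continuous-time walk. Let $0=\gamma_0<\gamma_1\le\dots\le\gamma_{n-1}$ be the eigenvalues of $h(I-P)$, with real orthonormal eigenfunctions $\varphi_i$. Constants $c,C$ may depend on $F$ and on fixed parameters, but not on the index of the sequence. Inequalities are asserted for large enough index.

As $F$ is not constant, there are $s_1<s_2$ such that
\begin{equation}\label{eq:window}
\P(\tc\in\mathcal I)\ge c,\qquad\text{where }\mathcal I=[T+s_1,T+s_2].
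\end{equation}

\subsection{Concentration forces mixing}

\begin{lemma}\label{lem:spectrum}
We have $\sum_{i\ge1}\gamma_i^{-2}\le C$. In particular $\gamma_1\ge c$, and for each $A$ at most $CA^2$ indices $i\ge1$ have $\gamma_i\le A$.
\end{lemma}

\begin{proof}
By \eqref{eq:window}, there are $v,y$ with $\P_v(\tc\in\mathcal I\mid Y=y)\ge c$. Let $\lambda_1\le\dots\le\lambda_{n-1}$ be the eigenvalues of $h(I-Q_y)$. Substituting $z=h/(h+q)$ in \eqref{eq:pgf} shows that the time taken by $n-1+B$ jumps has Laplace transform $\prod_i\lambda_i/(\lambda_i+q)$. So by Lemma \ref{lem:decomp}, given $Y=y$, the cover time has an independent summand which is a sum of independent exponential variables with rates $\lambda_i$.

This summand has a log-concave density and variance $\sigma^2=\sum_i\lambda_i^{-2}$. A log-concave density with variance $\sigma^2$ is bounded by $1/\sigma$ \cite[Lemma 5.5]{LV}. Hence $c\le(s_2-s_1)/\sigma$. Finally, $\lambda_i\le\gamma_i$ by Cauchy's interlacing theorem.
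\end{proof}

\begin{lemma}\label{lem:start}
If $T=\log n$, then $\max_v\|\P_v(X_{\delta T}\in\cdot)-\mu\|\to0$ for every fixed $\delta>0$.
\end{lemma}

\begin{proof}
Put $A=4/\delta$ and $u_0=\delta T/2$. For $S\subset V$,
\[
\P_v(X_u\in S)-\mu(S)=\sum_{i\ge1}e^{-\gamma_iu}\varphi_i(v)\langle\varphi_i,\mathbf 1_S\rangle .
\]
For $u\ge u_0$, the Cauchy--Schwarz inequality bounds the contribution of the terms with $\gamma_i>A$ by $e^{-Au}\mu(v)^{-1/2}\le1/n$. Let $g(u)$ be the sum of the other terms, so that $|g|\le2$ on $[u_0,\infty)$.

By Lemma \ref{lem:spectrum}, $g$ solves an equation $\prod_{i=1}^M(\partial_u+a_i)g=0$, where $M$ is fixed and $a\in[c,A]^M$. The supremum of a solution's absolute value over $[u_0,u_0+1]$ is a norm of its initial data $(g,g',\dots,g^{(M-1)})(u_0)$. This norm depends continuously on $a$ and does not depend on $u_0$. By compactness, the initial data of $g$ are bounded by a constant.

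Put $g_k=\prod_{i\le k}(\partial_u+a_i)g$. Then $g_M=0$ and $g_{k-1}'=-a_kg_{k-1}+g_k$. Downward induction on $k$ gives $|g(u_0+u)|\le C(1+u)^Me^{-cu}$, uniformly in $v$ and $S$. Take $u=\delta T/2$.
\end{proof}

From now on we assume, in addition to \eqref{eq:setting}, that
\begin{equation}\label{eq:stationary}
\|\P(X_{T/2}\in\cdot)-\mu\|\to0 .
\end{equation}
The next lemma shows that mixing from a typical vertex is far faster than this. Define
\[
d(b)=\sum_x\mu(x)\,\|\P_x(X_b\in\cdot)-\mu\| .
\]
We use the Kolmogorov--Rogozin inequality \cite{Ro} in the following form. If $N$ independent variables have densities bounded by $M$, then their sum lies in any given interval of length $L$ with probability at most $C(1+LM)/\sqrt N$.

\begin{lemma}\label{lem:mixing}
For every fixed $b>0$ we have $d(b)\to0$.
\end{lemma}

\begin{proof}
The spectral expansion gives $d(b)\le\sum_{i\ge1}e^{-\gamma_ib}\|\varphi_i\|_1^2$. By Lemma \ref{lem:spectrum}, the terms with $\gamma_i>A$ contribute at most $C\sup_{\gamma>A}\gamma^2e^{-\gamma b}$, which is small for large $A$, and there are boundedly many other terms. It therefore suffices to rule out the following: along a subsequence, some $\varphi=\varphi_i$ with $0<\gamma_i\le A$ has $\|\varphi\|_1\ge2\eta$, where $A$ and $\eta>0$ are fixed.

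Suppose that this happens. Since $\varphi$ has mean zero, $\|\varphi^+\|_1=\|\varphi^-\|_1\ge\eta$. Let $D=\{\varphi>0\}$ and $W=\{\varphi\le0\}$. We will prove that
\begin{equation}\label{eq:spread}
\P(\tc(W)\in\mathcal I)\to0 .
\end{equation}
The same argument for $-\varphi$ gives this for $W'=\{\varphi\ge0\}$. Since $\tc$ equals either $\tc(W)$ or $\tc(W')$, this contradicts \eqref{eq:window}.

Let $\Lambda$ be the restriction of $h(I-P)$ to $D$, and let $K_u=e^{-u\Lambda}$ be the semigroup of the walk killed on $W$. The function $\kappa=\Lambda\mathbf 1$ is the rate of jumping into $W$. A \emph{sojourn} is a maximal time interval spent in $D$ that begins with a jump from $W$. Its \emph{type} $(x,z)$ consists of its first and last vertices. By reversibility, in the stationary walk, sojourns of type $(x,z)$ with length in $du$ begin at rate $m_{xz}(u)\,du$, where
\[
m_{xz}(u)=\mu(x)\kappa(x)K_u(x,z)\kappa(z).
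\]
We claim that there are constants $c_1,C_1>0$ with
\begin{equation}\label{eq:flux}
\sum_{x,z}m_{xz}(u)\ge c_1\quad(3\le u\le4),\qquad\sum_{x,z}\sup_{u\ge3}m_{xz}(u)\le C_1 .
\end{equation}

For the first bound, note that $\mu(W)\ge\|\varphi^-\|_1^2\ge\eta^2$. A function $f$ supported on $D$ has $\Var_\mu f\ge\mu(W)\|f\|_2^2$, so all eigenvalues of $\Lambda$ are at least $\gamma_1\eta^2\ge c$. Also $\Lambda\varphi^+\le A\varphi^+$ on $D$, which implies $K_u\varphi^+\ge e^{-Au}\varphi^+$. Hence $\|K_u\mathbf 1\|_2\ge\langle K_u\mathbf 1,\varphi^+\rangle\ge\eta e^{-Au}$, and for $u\le4$,
\[
\sum_{x,z}m_{xz}(u)=\langle\kappa,K_u\kappa\rangle=\|\Lambda K_{u/2}\mathbf 1\|_2^2\ge c^2\eta^2e^{-4A}.
\]

For the second bound, put $r(x)=(K_1(x,x)/\mu(x))^{1/2}$. The spectral expansion of $K_u$ and the Cauchy--Schwarz inequality give $K_u(x,z)\le\mu(z)r(x)r(z)$ for $u\ge1$. Writing $K_u=K_1K_{u-2}K_1$, we get $K_u(x,z)\le\mu(z)\,K_1r(x)\,K_1r(z)$ for $u\ge3$. So the second sum in \eqref{eq:flux} is at most
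\[
\langle\kappa,K_1r\rangle^2\le\|\Lambda K_1\mathbf 1\|_2^2\,\|r\|_2^2\le\Tr K_1\le\sum_{i\ge0}e^{-\gamma_i}\le C_1 .
\]
Here we used $\sup_{\lambda\ge0}\lambda e^{-\lambda}\le1$, the bound $K_1(x,x)\le\P_x(X_1=x)$, and Lemma \ref{lem:spectrum}. This proves \eqref{eq:flux}.

Call a sojourn \emph{flexible} if its length lies in $[3,4]$ and its type satisfies
\[
\int_3^4m_{xz}(u)\,du\ge\frac{c_1}{2C_1}\,\sup_{u\ge3}m_{xz}(u).
\]
By \eqref{eq:flux}, flexible sojourns begin at rate at least $c_1/2$ in the stationary walk. Given that a sojourn is flexible, and given its type, its length has density at most $2C_1/c_1$.

Let $\mathcal A_k$ be the event that a flexible sojourn begins in $(5k,5k+1)$. It is determined by the walk on $[5k,5k+5]$. At most one flexible sojourn can begin in a unit interval, so $\P_\mu(\mathcal A_k)\ge c_1/2$. For $k\ne l$, the covariance of $\mathcal A_k$ and $\mathcal A_l$ under $\P_\mu$ is at most $e^{-5\gamma_1(|k-l|-1)}$. By Chebyshev's inequality, the number of flexible sojourns in $[T/2,3T/4]$ tends to infinity in probability for the stationary walk, and by \eqref{eq:stationary} also for our walk. Thus, if $N$ is the number of flexible sojourns before $\tc(W)$, then
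\begin{equation}\label{eq:many}
\P(\tc(W)\in\mathcal I,\ N\le k)\to0\qquad\text{for every fixed }k .
\end{equation}

Now delete all flexible sojourns from the trajectory, marking their places and types, and condition on the result. Sojourns visit no vertex of $W$. So the conditioning determines $N$, and it determines $\tc(W)$ minus the total length of the first $N$ flexible sojourns. By the strong Markov property, these lengths are conditionally independent, each with density proportional to the corresponding $m_{xz}$ on $[3,4]$. The Kolmogorov--Rogozin inequality gives $\P(\tc(W)\in\mathcal I,\ N>k)\le C/\sqrt k$. Together with \eqref{eq:many}, this proves \eqref{eq:spread}.
\end{proof}

\subsection{Cutting the walk into pieces}

By Lemma \ref{lem:mixing} and a diagonal argument, we can let $b$ depend on the index in such a way that
\[
b\to0\qquad\text{and}\qquad d(b)\le b .
\]
Fix such a sequence and put $\rho=\sqrt b$. For a fixed $\eps>0$, call a vertex $y$ \emph{slow} (or $\eps$-slow) if
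\[
\P_\mu(\tau_y\le\rho)\le(1+\eps)\rho .
\]

Let $u\ge T/2$, and consider the pair of paths $(X_r)_{r\le u}$ and $(X_r)_{r\ge u+b}$. If the second is replaced by an independent stationary walk, their joint law changes in total variation by at most
\[
\E\,\|\P_{X_u}(X_b\in\cdot)-\mu\|\le d(b)+\|\P(X_u\in\cdot)-\mu\|=o(1).
\]
We call this replacement \emph{cutting along} $(u,u+b)$. A bounded number of cuts along disjoint intervals costs $o(1)$.

A cut discards the vertices visited in the gap, and we must show that they do not matter. A union bound over vertices is too weak for this, and we use reversibility instead. For fixed $\eta>0$, let
\[
\mathcal N(x)=\{y:\ y\text{ is slow and }\P_x(\tau_y\le2b)\ge\eta\}.
\]

\begin{lemma}\label{lem:near}
We have $\max_x\P_\mu(\tau_{\mathcal N(x)}\le b)\to0$.
\end{lemma}

\begin{proof}
Let $\zeta$ be an independent exponential time with mean $b$. By reversibility and the strong Markov property at $\tau_y$,
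\[
\frac{\P_y(X_\zeta=x)}{\mu(x)}=\frac{\P_x(X_\zeta=y)}{\P_\mu(X_\zeta=y)}=\frac{\P_x(\tau_y\le\zeta)}{\P_\mu(\tau_y\le\zeta)} .
\]
For $y\in\mathcal N(x)$, the last ratio is at least $L:=\eta e^{-2}/((1+\eps)\rho+e^{-\rho/b})$, and $L\to\infty$. The strong Markov property at $\tau_{\mathcal N(x)}$ now gives
\[
\mu(x)=\P_\mu(X_\zeta=x)\ge\P_\mu(\tau_{\mathcal N(x)}\le\zeta)\,L\,\mu(x).
\]
Hence $\P_\mu(\tau_{\mathcal N(x)}\le b)\le e/L$.
\end{proof}

\begin{lemma}\label{lem:gaps}
Fix $K,a>0$ and an integer $m\ge1$. Put $u_i=T-K+ia$ and $J=\bigcup_{i=0}^{m-1}(u_i,u_i+b)$. Let $\mathcal B$ be the event that the walk visits all slow vertices during $[0,u_m]$, but not during $[0,u_m]\setminus J$. Then $\P(\mathcal B)\to0$.
\end{lemma}

\begin{proof}
Let $O$ be the set obtained from $[0,u_m]$ by removing the larger intervals $(u_i-b,u_i+2b)$, $0\le i<m$. Let $U^*$ be the set of slow vertices that are not visited during $O$, and let
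\[
\mathcal N=\bigcup_{i<m}\bigl(\mathcal N(X_{u_i-b})\cup\mathcal N(X_{u_i+2b})\bigr).
\]
Both sets are determined by the walk on $O$.

Suppose first that $U^*\not\subset\mathcal N$, and let $y$ be the first element of $U^*\setminus\mathcal N$ in a fixed ordering. On $\mathcal B$, the vertex $y$ is visited during $[u_i-b,u_i+b]$ or $[u_i,u_i+2b]$ for some $i<m$. Cut along $(u_i+b,u_i+2b)$. Then, given the walk on $O$, the path on $[u_i-b,u_i+b]$ is an unconditioned walk from $X_{u_i-b}$, and it visits $y$ with probability less than $\eta$. If instead we cut along $(u_i-b,u_i)$, then given the walk on $O$, the reversed path on $[u_i,u_i+2b]$ is an unconditioned walk from $X_{u_i+2b}$, and the same bound applies. Thus
\[
\P(\mathcal B,\ U^*\not\subset\mathcal N)\le2m\eta+o(1).
\]

Suppose next that $U^*\subset\mathcal N$. On $\mathcal B$, some slow vertex is visited during $J$ but not during $O$. So the walk visits $\mathcal N$ during $[u_i,u_i+b]$ for some $i<m$. Cut along both $(u_i-b,u_i)$ and $(u_i+b,u_i+2b)$. The path on $[u_i,u_i+b]$ becomes stationary and independent of $\mathcal N$, so Lemma \ref{lem:near} gives
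\[
\P(\mathcal B,\ U^*\subset\mathcal N)\le2m^2\max_x\P_\mu(\tau_{\mathcal N(x)}\le b)+o(1)=o(1).
\]
Since $\eta$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:limit}
Assume that for all fixed $\eps,K>0$, with high probability every vertex that is not $\eps$-slow is visited by time $T-K$. Then $F$ has the form \eqref{eq:gumbel}.
\end{lemma}

\begin{proof}
Fix $\eps,K,a>0$, and let $U$ be the set of slow vertices not visited by time $T-K$. Let $S_1,S_2,\dots$ be the ranges of independent stationary walks of duration $a-b$, independent of $U$. Let $M$ be the least $m\ge0$ such that $S_1\cup\dots\cup S_m\supset U$.

By the hypothesis and Lemma \ref{lem:gaps}, the event $\{\tc\le u_m\}$ coincides, up to probability $o(1)$, with the event that $U$ is covered during $\bigcup_{i=1}^m[u_{i-1}+b,u_i]$. Cutting along the $m$ intervals of $J$ and using \eqref{eq:cont}, we obtain
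\begin{equation}\label{eq:blocks}
\P(M\le m)\to F(ma-K)\qquad\text{for every fixed }m\ge0 .
\end{equation}

A slow vertex belongs to $S_i$ with probability at most $\lceil a/\rho\rceil(1+\eps)\rho\le(1+2\eps)a$. Let the sets $S_i$ arrive at the times of an independent Poisson process $\Pi$ of rate $1/((1+2\eps)a)$. Given $U$, Lemma \ref{lem:poisson} applies to the sets $S_i\cap U$. By convexity of $\M$, the function $u\mapsto\P(M\le\Pi_u)$ belongs to $\M$.

We now take three limits within $\M$. First, by \eqref{eq:blocks}, the function $u\mapsto\E F(a\Pi_u-K)$ belongs to $\M$. Next let $a\to0$, so that $a\Pi_u\to u/(1+2\eps)$ in probability. Finally let $\eps\to0$. As $F$ is continuous, we find that $u\mapsto F(u-K)$ belongs to $\M$. That is, for each $K$ there is a variable $N_K$ with values in $\{0,1,\dots,\infty\}$ such that
\[
F(s)=\E\,(1-e^{-K}e^{-s})^{N_K}\qquad(s>-K).
\]
Let $K\to\infty$ along a sequence for which $e^{-K}N_K$ converges in law in $[0,\infty]$, and call the limit $Z$. Since $\sup_k|(1-x)^k-e^{-kx}|\to0$ as $x\downarrow0$, we obtain \eqref{eq:gumbel}.
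\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gumbel}]
We may assume that $F$ is not constant. Take $h=t/\log n$, so that $T=\log n$. The discrete walk needs at least $n-1$ steps to cover the graph, so $t\ge n/2$ eventually, and hence $\sqrt t=o(h)$. By Theorem \ref{thm:local}, $F$ is Lipschitz. Thus we are in the setting \eqref{eq:setting}, and \eqref{eq:stationary} holds by Lemma \ref{lem:start}. It remains to verify the hypothesis of Lemma \ref{lem:limit} for the continuous-time walk.

Given $\eps$, choose $\delta>0$ with $(1+\eps)(1-2\delta)>1+\delta$. We show that with high probability, all vertices that are not slow are visited during $[\delta T,(1-\delta)T]$. By Lemma \ref{lem:start}, we may take the walk to be stationary on this interval. The interval contains $m=\lfloor(1-2\delta)T/(\rho+b)\rfloor$ pieces of duration $\rho$, separated by gaps of duration $b$.

Successively for each piece, and conditionally on the past up to the end of the preceding piece, couple its starting vertex optimally with a sample from $\mu$. This couples the pieces with $m$ independent stationary walks, in such a way that each piece differs from its copy with probability at most $d(b)\le b$. The expected number of pieces that differ is at most $mb\le\rho T$. So with high probability at most $\sqrt\rho\,T$ of them differ.

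If $y$ is not slow, the number $L_y$ of copies that visit $y$ is binomial with mean at least $(1+\eps)\rho m\ge(1+\delta)T$. Fix $\beta>0$ with $(1-e^{-\beta})(1+\delta)\ge1+\delta/2$. Then
\[
\P(L_y\le\sqrt\rho\,T)\le e^{\beta\sqrt\rho\,T}\,\E e^{-\beta L_y}\le e^{-(1+\delta/2-o(1))T}=o(1/n).
\]
By a union bound, with high probability every such $y$ is visited by more than $\sqrt\rho\,T$ copies, and hence by the walk itself. Since $(1-\delta)T\le T-K$ eventually, Lemma \ref{lem:limit} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:var}]
We return to discrete time. Put $t=\E_v\tc$ and $\xi=(\tc-t)\log n/t$. If the first inequality fails, there is a sequence of graphs with $n\to\infty$ and $\limsup\E\xi^2<\pi^2/6$. The variables $\xi$ are then tight. Along a subsequence, their distribution functions converge pointwise to the distribution function of a real random variable. By Theorem \ref{thm:gumbel}, this variable can be written as $\mathcal G+\log Z$ with independent summands and $0<Z<\infty$. Fatou's lemma gives
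\[
\liminf\E\xi^2\ge\E(\mathcal G+\log Z)^2\ge\Var\mathcal G=\frac{\pi^2}6,
\]
a contradiction. The second inequality follows from \eqref{eq:feige}.
\end{proof}

\section{Transitive graphs}\label{sec:transitive}

On a transitive graph, the law of $\tc$ does not depend on the starting vertex, and neither $\E_\mu\tau_y$ nor $\max_x\E_x\tau_y$ depends on $y$. This lets us dispense with the union bounds over vertices, which were the source of the factor $\log n$.

\begin{proof}[Proof of Theorem \ref{thm:transitive}]
(i) For the discrete walk, $\P_\mu(\tau_y>k)=\langle\mathbf 1,Q_y^k\mathbf 1\rangle\le\theta_y^k$, so $\E_\mu\tau_y\le1/(1-\theta_y)$. Every irreducible chain satisfies $\thit\le2\max_y\E_\mu\tau_y$ \cite[Lemma 10.2]{LP}. By transitivity, $1-\theta_y\le2/\thit$ for all $y$. Summing Lemma \ref{lem:hazard} over $y$ gives (i) with $C=258$.

(ii) Let $F$ be a nonconstant limit, and put $h=\thit$. The mean return time to a vertex is $n$, so $h\ge n-1$. By (i), $F$ is Lipschitz. Since $F(s)<1$ for some $s$, Markov's inequality and Matthews' bound give $t=O(\E_v\tc)=O(h\log n)$, so $\sqrt t=o(h)$. Thus \eqref{eq:setting} holds. We may start the walk from $\mu$, so \eqref{eq:stationary} holds too.

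Pass to the continuous-time walk of Section \ref{sec:gumbel}. In its units of time, $\max_x\E_x\tau_y=1$ for every $y$. By transitivity, $\|\P_x(X_b\in\cdot)-\mu\|=d(b)\le b$ for every $x$. Suppose that $y$ is not $\eps$-slow. Then from any vertex the walk hits $y$ within time $b+\rho$ with probability at least $(1+\eps)\rho-b$. Hence
\[
1=\max_x\E_x\tau_y\le\frac{b+\rho}{(1+\eps)\rho-b}=\frac{1+o(1)}{1+\eps},
\]
which is eventually false. So eventually all vertices are $\eps$-slow, and Lemma \ref{lem:limit} shows that $F$ has the form \eqref{eq:gumbel}. The variance bound follows as in the proof of Corollary \ref{cor:var}, with $t=\E_v\tc$ and $\xi=(\tc-t)/\thit$.
\end{proof}

\end{document}
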